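\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\IPC}{\mathrm{IPC}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}

\title{Fractal dimension of the invasion percolation cluster\\ on the cubic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the invasion percolation cluster (IPC) on $\Z^3$ has the same fractal dimension as a large critical percolation cluster, as the first simulations of the model suggested. If $\pi(n)$ is the critical one-arm probability, then a vertex $x$ is invaded with probability comparable to $\pi(|x|)$, and the invaded volume within distance $n$ is of order $n^3\pi(n)$.

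We also show that the first pond has, up to constants, the radius tail, volume tail and two-point function of the critical cluster, and we find the rate at which the accepted weights approach $p_c$.
\end{abstract}

\section{Introduction and main results}

Invasion percolation has no parameter, yet it is believed to produce the fractal geometry of critical percolation. This belief goes back to the simulations of Wilkinson and Willemsen \cite{WW} and Wilkinson and Barsony \cite{WB}, who studied the process in two and three dimensions as a model of flow in porous rock. Chayes, Chayes and Newman \cite{CCN} began its rigorous comparison with percolation. On a regular tree the picture is very complete: the cluster was described by Angel, Goodman, den Hollander and Slade \cite{AGHS}, and its scaling limit was found by Angel, Goodman and Merle \cite{AGM}. In the plane, Zhang \cite{Zhang} and J\'arai \cite{Jarai} showed that its volume grows like that of a critical cluster, using planar duality and Kesten's near-critical theory \cite{Kesten}. We treat three dimensions, the case for which the model was designed.

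Give the edges of $\Z^3$ independent weights, uniform on $[0,1]$. Starting from the origin, repeatedly add the edge of least weight among the edges that touch the current graph and do not belong to it. The IPC is the set of vertices eventually reached. No trapping rule is imposed. An edge is \emph{$p$-open} if its weight is at most $p$. The $p$-open edges form Bernoulli percolation, with law $\P_p$ and critical point $p_c$.

Let $|x|$ be the supremum norm, $B(n)=\{x:|x|\le n\}$ and $\partial B(n)=\{x:|x|=n\}$. Put
\[
\pi(n)=\P_{p_c}(0\lr\partial B(n)).
\]
We write $f\lesssim g$ if $f\le Cg$ for a constant $C$, and $f\asymp g$ if also $g\lesssim f$.

\subsection{Volume of the cluster}

A critical cluster conditioned to reach distance $n$ has of order $n^3\pi(n)$ vertices in $B(n)$, by a recent theorem of Guo, Li and Zeng \cite{GLZ}. Our main results say that the IPC has the same density and the same volume.

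\begin{theorem}\label{Tpoint}
Uniformly in $x\in\Z^3$,
\[
\P(x\in\IPC)\asymp\pi(|x|).
\]
\end{theorem}

\begin{theorem}\label{Tvolume}
Let $V_n=|\IPC\cap B(n)|$. Then $\E V_n\asymp n^3\pi(n)$, and the variables $V_n/(n^3\pi(n))$ are tight in $(0,\infty)$. Almost surely,
\[
V_n=n^{3+o(1)}\pi(n)\qquad\text{as }n\to\infty.
\]
\end{theorem}

Thus the upper and lower mass dimensions of the IPC equal those of critical percolation. If $\pi(n)=n^{-\beta/\nu+o(1)}$, the dimension is $3-\beta/\nu$, which is numerically $2.523$ \cite{Wang}. The theorems also show that the rescaled counting measures of the IPC have nondegenerate subsequential limits.

The IPC is a union of critical clusters, and a priori most of its mass could lie in the very numerous small ones. The next result rules this out.

\begin{theorem}\label{Tlarge}
There is $\kappa>0$ such that, for $1\le t\le|x|$,
\[
\P\bigl(x\in\IPC,\text{ the $p_c$-open cluster of $x$ does not reach distance $t$}\bigr)
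\lesssim (t/|x|)^\kappa\,\pi(|x|).
\]
\end{theorem}

\subsection{The first pond and the accepted weights}

The \emph{first pond} $\cP$ is the union over $p$ of those $p$-open clusters of the origin that are finite. It is the region filled before the invasion accepts its heaviest edge. It contains the $p_c$-open cluster $C_0$ of the origin.

\begin{theorem}\label{Tpond}
Uniformly in $n,v\ge1$ and $x\in\Z^3$,
\[
\P(\cP\text{ meets }\partial B(n))\asymp\pi(n),\qquad
\P(x\in\cP)\asymp\P(x\in C_0),\qquad
\P(|\cP|\ge v)\asymp\P(|C_0|\ge v).
\]
\end{theorem}

For planar ponds, see \cite{BJV,DSV}. On the tree, the largest weight accepted beyond height $n$ exceeds $p_c$ by order $1/n$, and the limit of this excess drives the process in \cite{AGM}. To state the lattice counterpart, remove an edge at the origin. Let $\pi_2(n)$ be the probability at $p_c$ that its endpoints lie in distinct open clusters of $B(n)$, both of which meet $\partial B(n)$.

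\begin{theorem}\label{Tweights}
Let $W_n$ be the supremum of the weights accepted after the invasion first reaches $\partial B(n)$. The variables $n^3\pi_2(n)(W_n-p_c)$ are tight in $(0,\infty)$.
\end{theorem}

We do not prove that the exponent $\beta/\nu$ exists, nor that the scaling limit is unique. Dimensions four and five are not covered, because our proofs need $\pi(n)$ to decay more slowly than $1/n$.

\section{Background and overview}

\subsection{Notation}

For real $r\ge0$, let $B(z,r)=\{y\in\Z^3:|y-z|\le r\}$ and $\partial B(z,r)=\{y:|y-z|=\lfloor r\rfloor\}$. The edges of a set are those with both endpoints in it. A \emph{connected set} is finite and connected in the lattice. Connected sets and paths need not be open unless we say so. Constants $c,C$ may change from line to line. For the Harris and BK inequalities and Russo's formula, see \cite{Grimmett}. By \emph{finite energy} we mean that a bounded number of edges can be opened or closed at bounded cost.

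\subsection{Two recent results}

Apart from classical tools, we use the following two theorems. Both are from recent preprints, and the proof of the first uses an annulus estimate from a companion paper announced in \cite{GLZ}.

\begin{theorem}[Guo, Li and Zeng {\cite[Theorems 1.1 and 1.2]{GLZ}}]\label{TGLZ}
There are $0<\kappa\le\zeta<1$ and $K_0\ge1$ such that on $\Z^3$, for $1\le r\le R$, $x\ne0$ and $n\ge1$,
\begin{gather}
(r/R)^\zeta\lesssim\pi(R)/\pi(r)\asymp\P_{p_c}(B(r)\lr\partial B(R))\lesssim(r/R)^\kappa,\label{G1}\\
\P_{p_c}(0\lr x\text{ in }B(K_0|x|))\asymp\P_{p_c}(0\lr x)\asymp\pi(|x|)^2,\label{G2}\\
\P(|C_0|\ge n^3\pi(n))\asymp\pi(n).\label{G3}
\end{gather}
\end{theorem}

In particular, critical clusters are finite. Also, for $t=|x-x'|\le2\ell$,
\begin{equation}\label{pair}
\P_{p_c}\bigl(x\lr\partial B(x,\ell),\ x'\lr\partial B(x',\ell)\bigr)\lesssim\pi(t)\pi(\ell).
\end{equation}
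Indeed, if $1\le t\le\ell/4$, the event requires arms of length $t/3$ from $x$ and $x'$ and a crossing from $B(x,2t)$ to $\partial B(x,\ell)$, and these are independent. If $t>\ell/4$, two arms of length $\ell/12$ suffice.

\begin{theorem}[Feng {\cite[Theorem 2]{Feng}}]\label{TFeng}
Let the edges of a finite graph be open independently, with arbitrary probabilities in $[0,1]$. Let $o$ be a vertex and $A,T$ vertex sets, with $o\notin A$ and $\P(o\lr A)>0$. Then
\[
\P(o\nlr T\mid o\lr A)\le\max_\gamma\P(\gamma\nlr T)^{1/3},
\]
where $\gamma$ ranges over the vertex sets of self-avoiding paths from $o$ to $A$.
\end{theorem}

We use it in three forms.

\begin{lemma}\label{Lfeng}
In the same setting, let $O,A,T,O',A'$ be vertex sets. Let $\gamma$ range over the paths from $O$ to $A$, and $\gamma'$ over the paths from $O'$ to $A'$.
\begin{itemize}
\item[(i)] If always $\P(O\cup\gamma\nlr T)\le\eps$, then $\P(O\lr A,\,O\nlr T)\le\eps^{1/3}\P(O\lr A)$.
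\item[(ii)] If always $\P(O\cup\gamma\lr T)\ge b$, then $\P(O\lr A,\,O\lr T)\ge\frac b3\P(O\lr A)$.
\item[(iii)] If always $\P(\gamma\lr\gamma')\ge b$, then $\P(O\lr O')\ge\frac b9\P(O\lr A)\P(O'\lr A')$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is trivial if $O$ meets $A$. Otherwise, contract $O$ to a vertex. Part (ii) follows since $1-(1-b)^{1/3}\ge b/3$. For (iii), part (ii) gives $\P(O'\lr\gamma)\ge\frac b3\P(O'\lr A')$ for every $\gamma$. Now apply (ii) with $T=O'$.
\end{proof}

\subsection{Joining connected sets}

The inequality $\zeta<1$ allows any two large connected sets to be joined. The next lemma is a variant of the path-hitting estimate in \cite{GLZ}.

\begin{lemma}\label{Ljoin}
There are $K\ge10$ and $c>0$ with the following property. If $s>0$ and $\Gamma,\Gamma'$ are connected sets of diameter at least $s$ which meet $B(z,4s)$, then
\[
\P_{p_c}(\Gamma\lr\Gamma'\text{ in }B(z,Ks))\ge c.
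\]
\end{lemma}

\begin{proof}
By finite energy we may assume $s\ge100$. Choose $u\in\Gamma$ and $v\in\Gamma'$ in $B(z,5s)$ with $|u-v|\ge s/4$. For $1\le i\le m=\lfloor s/100\rfloor$, choose $x_i\in\Gamma$ at distance $i$ from $u$ and $y_i\in\Gamma'$ at distance $i$ from $v$. Put $K=10K_0+10$, and let $X$ count the pairs $(i,j)$ with $x_i\lr y_j$ in $B(z,Ks)$. By \eqref{G1} and \eqref{G2}, $\E X\gtrsim m^2\pi(s)^2$.

Both vertices of a counted pair have arms of length $s/20$. The arms from the $x_i$ are independent of those from the $y_j$. Since $|x_i-x_{i'}|\ge|i-i'|$, and likewise for the $y_j$, \eqref{pair} gives
\[
\E X^2\lesssim\Bigl(\sum_{i,i'\le m}\pi(|i-i'|)\pi(s)\Bigr)^2\lesssim m^4\pi(s)^4.
\]
The last step uses $\zeta<1$. Hence $\P(X>0)\ge c$.
\end{proof}

A \emph{chain} is a sequence of boxes $B(z_i,s_i)$, $1\le i\le k$, with $s_i\ge1$, $|z_{i+1}-z_i|\le s_i$ and $s_{i+1}\ge s_i/2$. Its \emph{tube} is $\bigcup_iB(z_i,Ks_i)$.

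\begin{lemma}\label{Lchain}
Let connected sets $\Gamma$ and $\Gamma'$ meet the first and the last box of a chain, respectively. If neither is contained in any $B(z_i,2s_i)$, then $\P_{p_c}(\Gamma\lr\Gamma'\text{ in the tube})\ge c^k$.
\end{lemma}

\begin{proof}
Close all edges outside the tube. If $\gamma$ is a path from $\Gamma$ to the $i$th box, then $\Gamma\cup\gamma$ is connected and has diameter at least $s_i$. By Lemma~\ref{Ljoin} with $s=s_i/2$, it is joined with probability at least $c$ to the next box, or to $\Gamma'$ when $i=k$. Apply Lemma~\ref{Lfeng}(ii) $k$ times.
\end{proof}

Both lemmas remain true for any product measure with parameters at least $p_c$. For such a measure, Lemmas~\ref{Lfeng}(iii) and~\ref{Ljoin} give, for integers $1\le r\le R/8$,
\begin{equation}\label{QM1}
\P(0\lr\partial B(r))\,\P(B(4r)\lr\partial B(R))\lesssim\P(0\lr\partial B(R)).
\end{equation}

\subsection{Overview}

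Theorem~\ref{TGLZ} concerns $p_c$ only, whereas the invasion accepts heavier edges at every scale. In Section~\ref{Swindow} we define a level $p(n)>p_c$ at which percolation becomes visibly supercritical at scale $n$. Two things must then be shown.

The first is that raising the parameter to $p(n)$ changes $\pi(n)$ by at most a constant factor. Sections~\ref{Sarms} and~\ref{Sstable} prove this along the lines of Kesten \cite{Kesten}; see also Nolin \cite{Nolin}. In place of planarity, we join arms through insulated tubes, using Feng's inequality conditionally on everything outside the tubes.

The second is that the invasion reaches an infinite $p(n)$-open cluster within distance $O(n)$. In the plane, open circuits force this. In three dimensions the invasion might pass between the branches of that cluster. In Section~\ref{Sconfine} we cut the range of levels into a bounded number of intervals per scale, and show that the invasion cannot travel far during any one of them.

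Section~\ref{Sproofs} combines these facts. Its upper bounds use a decomposition by levels, as in \cite{Jarai}. Its lower bounds attach vertices to an invaded cluster and then force that cluster to be finite, so that the invasion has to fill it.

\section{The near-critical window}\label{Swindow}

Let $w_p(r)=\P_p(B(r)\lr\partial B(2r))$. The following finite-size criterion is a multiscale version of the renormalization used by Kozma and Nitzan \cite{KN} and Feng \cite{Feng}.

\begin{prop}\label{Pcriterion}
There are $\delta_0,\alpha>0$ and an integer $r_0$ with the following property. If $p\ge p_c$ and $w_p(r)\ge1-\delta_0$ for an integer $r\ge r_0$, then every connected set $\Gamma$ satisfies
\[
\P_p(\Gamma\nlr\infty)\le C\exp\bigl(-c(\diam\Gamma/r)^\alpha\bigr).
\]
\end{prop}

For $s\ge1$, let $\eps(s)$ be the supremum of $\P_p(\Gamma\nlr B(z,s)\text{ in }B(z,10s))$ over $z$ and over connected sets $\Gamma$ of diameter at least $s$ which meet $B(z,4s)$. Suppose that $\diam\Gamma\ge s$, $z_0\in\Gamma$ and $|z_{i+1}-z_i|\le3s$. Arguing as in Lemma~\ref{Lchain}, but with Lemma~\ref{Lfeng}(i), we get
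\begin{equation}\label{nearone}
\P_p\Bigl(\Gamma\nlr B(z_k,s)\text{ in }\bigcup_{i\le k}B(z_i,10s)\Bigr)\le k\,\eps(s)^{1/3}.
\end{equation}

\begin{claim}\label{Crec}
With $M=10^5$, we have $\eps(Ms)\le(5M)^9\eps(s)^3$.
\end{claim}

\begin{proof}
Let $S=Ms$, and let $\Gamma$ have diameter at least $S$ and contain $u\in B(z,4S)$. Inside $B(u,S/4)$, it contains a path from $u$ to some $w\in\partial B(u,S/4)$. The vectors $v\in\mathbb R^3$ with $|u+v-z|\le S/2$ fill a cube of side $S$. We can choose one whose angle with $w-u$ has sine at least $1/16$.

The path then contains vertices $u_1,\dots,u_9$ whose coordinates in some direction orthogonal to $v$ are at least $S/1000$ apart. Apply \eqref{nearone} along each segment from $u_j$ to $u_j+v$, with at most $5M$ steps. Each final box lies in $B(z,S)$. The nine regions used are disjoint subsets of $B(z,10S)$, so the nine attempts are independent.
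\end{proof}

\begin{claim}\label{Cbase}
For suitable $\delta_0$ and $r_0$, the hypothesis of Proposition~\ref{Pcriterion} implies $\eps(10r)\le(5M)^{-9}$.
\end{claim}

\begin{proof}
Fix $\eta>0$. Let $h=r/m$, where $m$ is large and $r_0\ge4Km$. Two connected sets of diameter at least $r/2$ which meet $B(z,h)$ both meet $\partial B(z,\ell)$ for every power of two $\ell\in[h,r/4]$. Apply Lemma~\ref{Lchain} along each of these surfaces, with boxes of radius $\ell/(4K)$. The tubes are disjoint. So we can fix $m$ such that any two such sets are joined in $B(z,r)$ with probability at least $1-\eta^3$.

Cover $B(r)$ and $\partial B(2r)$ by at most $Cm^3$ boxes of radius $h$, centered in these sets. By the Harris inequality, some box of the first cover is joined in $B(2r)$ to some box of the second with probability at least $1-\delta_0^{1/(Cm^6)}$. This exceeds $1-\eta$ if $\delta_0$ is small. The two centers differ by a vector $v$ with $r\le|v|\le3r$.

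Let $v'$ be any image of $v$ under permutations and sign changes of the coordinates. Let $\Gamma$ be a connected set of diameter at least $r/2$ which meets $B(z,h)$. Lemma~\ref{Lfeng}(i), with $O=B(z+v',h)$, $A=B(z,h)$ and $T=\Gamma$, shows that
\[
\P_p\bigl(\Gamma\nlr B(z+v',h)\text{ in }B(z,4r)\bigr)\le2\eta.
\]
Two suitable steps $v'$ add up to a move of length $2|v|$ in any prescribed coordinate direction. From any point of $B(z,40r)$ we can therefore reach $B(z,3r)$ in at most $120$ steps, without leaving $B(z,43r)$. As in \eqref{nearone}, $\eps(10r)\le120(2\eta)^{1/3}$. Take $\eta$ small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pcriterion}]
Put $s_j=10rM^j$. The claims give $\eps(s_j)\le2^{-2^j}$. Let $u\in\Gamma$ and $\diam\Gamma\ge2s_k$, so that $\Gamma$ meets $\partial B(u,s_k)$. By \eqref{nearone}, a connected set which contains $u$ and meets $\partial B(u,s_j)$ fails to be joined to $\partial B(u,s_{j+1})$ with probability at most $M\eps(s_j)^{1/3}$. Lemma~\ref{Lfeng}(i) now gives
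\[
\P_p(\Gamma\nlr\infty)\le\sum_{j\ge k}M^{1/3}\eps(s_j)^{1/9}\le Ce^{-c2^k}.
\]
This is the assertion, with $\alpha=\log2/\log M$.
\end{proof}

For $n\ge r_0$ define
\[
p(n)=\min\Bigl\{p\ge p_c:\max_{r_0\le r\le n}w_p(r)\ge1-\delta_0\Bigr\}.
\]
Since critical clusters are finite, the proposition implies $p(n)>p_c$. Clearly $p(n)\le p(r_0)<1$ and $p(n)\downarrow p_c$. Call a product measure \emph{$n$-critical} if all its parameters lie in $[p_c,p(n)]$. By continuity of $w_p(r)$ in $p$, and by finite energy when $r<r_0$, there is $\delta_1>0$ such that every $n$-critical measure satisfies
\begin{equation}\label{block}
\P(B(z,r)\nlr\partial B(z,2r))\ge\delta_1\qquad\text{for integers }1\le r\le n.
\end{equation}
Using disjoint annuli, and decreasing $\kappa$ if necessary, we get
\begin{equation}\label{decay}
\P(B(z,r)\lr\partial B(z,R))\lesssim(r/R)^\kappa\qquad\text{for }1\le r\le R\le n.
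\end{equation}
On the other hand, if $q\ge p(n)$ and $O,A$ are finite sets at distance at least $s$, then
\begin{equation}\label{super}
\P_q(O\lr A,\ O\nlr\infty)\le Ce^{-c(s/n)^\alpha}.
\end{equation}
This follows from Proposition~\ref{Pcriterion} and Lemma~\ref{Lfeng}(i), with $T=\partial B(N)$ and $N\to\infty$.

\section{Two arms and pivotal edges}\label{Sarms}

\subsection{Notation}

Let $e=\{z,z'\}$ be an edge and write $B_r=B(z,r)$. Let $\cA_e(r)$ be the event that, with $e$ removed, $z$ and $z'$ lie in distinct open clusters of $B_r$ which both meet $\partial B_r$. Its probability $a_e(r)$ decreases in $r$ and equals $\pi_2(r)$ at $p_c$.

In this section $R,r,r',t$ are powers of two, $R$ exceeds a large constant $R_0$, and $\P$ is $8R$-critical. We work in $B(8R)$, and set
\[
S_1=B(R),\qquad S_2=\partial B(8R),\qquad E=\{S_1\lr S_2\}.
\]
Assume that $2R\le|z|\le7R$. For $r\le R/2$, let $\cF_z(r)$ be the event that, with the edges of $B_r$ removed, $S_1$ and $S_2$ are both joined to $B_r$ but not to each other. Its probability $f_z(r)$ increases in $r$. If $e$ is pivotal for $E$, then $\cA_e(r)$ and $\cF_z(r)$ occur. Our goal is a converse in probability.

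\begin{prop}\label{PQM}
For $t\le2^{-12}R$, we have $\P(e\text{ is pivotal for }E)\gtrsim a_e(t)f_z(256t)$.
\end{prop}

We begin with the largest scale.

\begin{lemma}\label{Ltop}
There is $c_1>0$ such that $f_z(R/32)\ge c_1$.
\end{lemma}

\begin{proof}
Let $t=R/32$ and $m=|z|$. Cover $\partial B(m)$ by a bounded number of boxes of radius $t/8$ centered on it. By \eqref{block} and the Harris inequality, with probability at least $c$ none of the annuli around these boxes is crossed. Then $E$ fails. This event depends only on the edges of the shell $\{y:\bigl||y|-m\bigr|\le t/4\}$. Now apply Lemma~\ref{Lchain} along the ray from $0$ through $z$, with boxes of radius $t/(8K)$. It joins each of $S_1,S_2$ to $B_t$ outside the shell with probability at least $c$. The three events are independent.
\end{proof}

Until the end of the proof of Proposition~\ref{PQM}, the edge $e$ is removed and we drop the subscripts $e,z$.

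\subsection{Separating the arms}

Let $0<\delta\le1/32$. Two sets $X,Y$ are \emph{separated at radius $r$} if there are $x\in X\cap\partial B_r$ and $y\in Y\cap\partial B_r$ with $\operatorname{dist}(x,Y)>\delta r$ and $\operatorname{dist}(y,X)>\delta r$. Only one such point is required of each set.

Let $a^\delta(r)$ be the probability that $\cA(2r)$ occurs and the clusters of $z$ and $z'$ in $B_r$ are separated at radius $r$. Let $f^\delta(r)$ be the probability that $\cF(r/2)$ occurs and the sets joined to $S_1$ and to $S_2$ without the edges of $B_r$ are separated at radius $r$.

\begin{lemma}\label{Lsep}
For every $\eta>0$ there is $\delta$ such that, for $1/\delta\le r\le R/4$,
\[
a(2r)\le a^\delta(r)+\eta\,a(r/2),\qquad f(r/2)\le f^\delta(r)+\eta\,f(2r).
\]
\end{lemma}

\begin{proof}
Consider the annulus formed by the edges of $B_r$ that are not edges of $B_{r/2}$. For each open cluster $Z$ of the annulus which crosses it, choose $x(Z)\in Z\cap\partial B_r$ by a fixed rule. Call $Z$ \emph{bad} if the annulus contains an open path, disjoint from $Z$, from $B(x(Z),\delta r)$ to $\partial B(x(Z),r/4)$.

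Given that $Z$ is a cluster, the edges not touching $Z$ have their original law. By \eqref{decay}, $Z$ is then bad with probability at most $C\delta^\kappa$. By \eqref{block} and the BK inequality, the expected number of crossing clusters is at most $1/\delta_1$. So for small $\delta$, a bad cluster exists with probability at most $\eta$.

On $\cA(2r)$, the clusters of $z$ and $z'$ in $B_r$ each contain a crossing cluster of the annulus. If neither of those is bad, their chosen points show separation. The annulus is independent of $\cA(r/2)$, and the first inequality follows. For the second, use the annulus between $B_r$ and $B_{2r}$, again with $x(Z)\in\partial B_r$.
\end{proof}

\subsection{Joining separated arms}

\begin{lemma}\label{Lglue}
There is $\omega<\infty$, not depending on $\delta$, such that for $r\ge r_1(\delta)$ and $256r\le r'\le R/4$,
\[
\P(e\text{ is pivotal for }E)\ge c(\delta)(r/r')^\omega a^\delta(r)f^\delta(r').
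\]
\end{lemma}

\begin{proof}
Write $\|w\|=|w-z|$. On the shell $\Sigma=\{r/2\le\|w\|\le2r'\}$ we use the mesh size
\[
\rho(w)=\lambda\min\bigl\{\delta r+(\|w\|-8r)_+,\ \delta r'+(r'/8-\|w\|)_+\bigr\}.
\]
Here $\lambda$ is a small constant depending only on $K$, and $r_1(\delta)$ is a power of two with $\lambda\delta r_1\ge100$. The function $\rho$ is $\lambda$-Lipschitz and lies between $\lambda\delta\|w\|/8$ and $\lambda\|w\|$. It is at least $\lambda\|w\|/2$ when $16r\le\|w\|\le r'/16$. Hence $\Sigma$ can be covered by at most
\[
k=C(\delta)+C\log(r'/r)
\]
boxes $B(w,\lfloor\rho(w)/10\rfloor)$, where $C$ does not depend on $\delta$.

\emph{Step 1: Landing points.} Let $X,Y$ be the clusters of $z,z'$ in $B_r$. Let $X',Y'$ be the sets joined to $S_1,S_2$ without the edges of $B_{r'}$. For $x_0,y_0\in\partial B_r$ and $x_0',y_0'\in\partial B_{r'}$, let $H$ be the event that
\begin{itemize}
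\item $z\nlr z'$ in $B_{2r}$, and $S_1\nlr S_2$ without the edges of $B_{r'/2}$;
\item $X,Y,X',Y'$ meet $B(w,\rho(w))$ for $w=x_0,y_0,x_0',y_0'$, respectively;
\item $\operatorname{dist}(x_0,Y)$ and $\operatorname{dist}(y_0,X)$ are at least $\delta r/2$, and $\operatorname{dist}(x_0',Y')$ and $\operatorname{dist}(y_0',X')$ are at least $\delta r'/2$.
\end{itemize}
The events defining $a^\delta(r)$ and $f^\delta(r')$ are independent. Taking the four points from nets of cardinality $C(\delta)$, we can fix them so that $\P(H)\ge c(\delta)a^\delta(r)f^\delta(r')$. We may assume $\P(H)>0$.

\emph{Step 2: Two tubes.} The direction of a point $w$ is $(w-z)/\|w\|$. The directions of $x_0$ and $y_0$ are at least $\delta/4$ apart. Choose $d\in\{\pm(1,0,0)\}$ at distance at least $1$ from the direction of $y_0$. We draw two curves.

The first runs radially from $x_0$ to $\|w\|=3r$. It follows this surface to direction $d$, keeping its direction $\delta/8$ away from that of $y_0$, and then continues radially. The second runs radially from $y_0$ to $\|w\|=6r$. It follows this surface to direction $-d$, keeping its direction $1/2$ away from $d$, and then continues radially. Do the same inwards from $x_0'$ and $y_0'$, turning at radii $r'/3$ and $r'/6$, and join the pieces along the two half-axes. After exchanging the names of $S_1$ and $S_2$ if necessary, the first curve ends at $x_0'$.

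Each point $w$ of either curve is at distance at least $c\rho(w)/\lambda$ from the other, where $c$ is absolute. Along each curve, from its first to its last point, place a chain of at most $Ck$ boxes $B(w,\rho(w))$. Let $T_1,T_2$ be the two tubes, and put
\[
U_1=T_1\cup X\cup X',\qquad U_2=T_2\cup Y\cup Y'.
\]
If $\lambda$ is small enough, the tubes lie in $\Sigma$, and on $H$
\begin{equation}\label{apart}
\operatorname{dist}(w,U_2)>\rho(w)\text{ for }w\in T_1,\qquad
\operatorname{dist}(w,U_1)>\rho(w)\text{ for }w\in T_2.
\end{equation}
For the distance between the tubes this follows from the distance between the curves. For the distance from $T_1$ to $Y$, note that the curve leaves $B_r$ radially. So a point $w\in T_1$ within $\rho(w)$ of $B_r$ is within $\delta r/4$ of $x_0$. The other three cases are the same.

\emph{Step 3: Insulation.} Reveal the four sets $X,Y,X',Y'$. That is, reveal the edges of $B_r$ touching $X\cup Y$, and the edges touching $X'\cup Y'$ that are not edges of $B_{r'}$. Let $N$ be the event that no open path of unrevealed edges leads from any $w\in\Sigma$ to distance $\rho(w)$ or more. Given the revealed edges, $H$ and $N$ are decreasing. Applying \eqref{block} to the boxes covering $\Sigma$, and using the Harris inequality, we get
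\[
\P(H\cap N)\ge\delta_1^k\,\P(H).
\]

We claim that $U_1\nlr U_2$ on $H\cap N$. The two sets are disjoint. A revealed open edge has both endpoints in the same $U_i$, so a shortest open path between them would use only unrevealed edges. By \eqref{apart} and $N$, neither of its endpoints is in a tube. It therefore starts in $X\cap\partial B_r$ or in $X'\cap\partial B_{r'}$. By $N$, it joins $X$ to $Y$ inside $B_{2r}$, or $X'$ to $Y'$ outside $B_{r'/2}$. Both are excluded by $H$.

\emph{Step 4: Crossing the tubes.} Let
\[
I=\bigl\{T_1\cup\{z\}\cup S_1\nlr T_2\cup\{z'\}\cup S_2\bigr\}.
\]
This event contains $H\cap N$. It is determined by the configuration $\xi$ of all edges other than those of $T_1$ and of $T_2$. Condition on $\xi\in I$, and on nothing else. Consider the four events that $z$ and $z'$ are joined in $B_r$ to the first boxes of their chains, and that $S_1$ and $S_2$ are joined to the last boxes of their chains without the edges of $B_{r'}$. Because $\xi\in I$, each event depends only on one end of one tube. They are thus conditionally independent. If $\Pi(\xi)$ is the product of their conditional probabilities, then
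\[
\P(H\cap N)\le\E[\mathbf 1_I\,\Pi(\xi)].
\]
The conditional law is a product measure with parameters at least $p_c$ in the tubes. Lemma~\ref{Lchain}, Lemma~\ref{Lfeng}(iii) and the Harris inequality give
\[
\P(z\lr S_1,\ z'\lr S_2\mid\xi)\ge c^{Ck}\,\Pi(\xi).
\]
Together with $I$, these connections make $e$ pivotal. So $e$ is pivotal with probability at least $c^{Ck}\delta_1^k\P(H)$, which is the required bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PQM}]
Take $\eta=\min\{4^{-\omega-1},c_1/2\}$, and fix $\delta$ by Lemma~\ref{Lsep}. By finite energy, $a^\delta(r)\ge c$ for $r\in\{r_1,2r_1\}$. In particular $a(2r_1)\ge c$, so we may assume $t\ge2r_1$. By Lemmas~\ref{Ltop} and~\ref{Lsep}, $f^\delta(r')\ge c_1/2$ for $r'\in\{R/16,R/8\}$. Iterating Lemma~\ref{Lsep} until these radii are reached gives
\[
a(t)\lesssim\sum_{r_1\le r\le t/2}(r/t)^{\omega+1}a^\delta(r),\qquad
f(256t)\lesssim\sum_{512t\le r'\le R/8}(t/r')^{\omega+1}f^\delta(r').
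\]
Multiply and apply Lemma~\ref{Lglue}. The remaining sum of $r/r'$ over powers of two is bounded.
\end{proof}

\subsection{Counting pivotal edges}

Next we show that there are many pivotal boxes. The use of a revealment bound for this purpose follows the planar arguments of Garban \cite[Appendix B]{SS} and van den Berg and Nolin \cite{BN}. We use the inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS}. If an algorithm determines an event $G$ by querying independent variables, then
\[
\P(G)(1-\P(G))\le\sum_i\P(i\text{ is queried})\,\P(\text{resampling $i$ changes }\mathbf 1_G).
\]

\begin{lemma}\label{Lcount}
For $p_c\le q\le p(8R)$ and $t\le2^{-12}R$,
\[
t^3\,\P_q(\cA_e(t))\lesssim(t/R)^\kappa\,\frac{d}{dq}\P_q(E).
\]
\end{lemma}

\begin{proof}
Choose integers $R_1\in[5R/2,3R]$ and $R_2\in[6R,13R/2]$. Let $D$ be the edge set of $\{R_1\le|y|\le R_2\}$. Tile $\Z^3$ by cubes $Q$ of side $t$, and group the edges of $D$ by the cube containing their lexicographically smaller endpoint. In each cube meeting $\{5R/2\le|y|\le13R/2\}$, let $z_Q$ minimize $f_z(t)$.

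Condition on the edges outside $D$. We can determine $E$ by exploring, one group at a time, the clusters in $D$ of $\partial B(R_1)\cup\partial B(R_2)$. By \eqref{decay}, the group of $Q$ is queried with probability at most $C\min\{1,(t/d_Q)^\kappa\}$, where $d_Q$ is the distance from $z_Q$ to these two surfaces. Resampling this group can change $\mathbf 1_E$ only if $\cF_{z_Q}(t)$ occurs.

The conditional probability that $E$ fails is at least $\delta_1$, by \eqref{block} with $r=3R$. Also $\P_q(E)\ge c$, by \eqref{G1}. Apply the inequality above, and average first over the outside edges and then uniformly over $R_1,R_2$. Since $\kappa<1$, we obtain
\[
1\lesssim(t/R)^\kappa\sum_Qf_{z_Q}(t)\le(t/R)^\kappa\,t^{-3}\sum_{2R\le|z|\le7R}f_z(256t).
\]
Multiply by $t^3\P_q(\cA_e(t))$, which does not depend on $e$. Proposition~\ref{PQM} and Russo's formula finish the proof.
\end{proof}

\section{Stability of arm probabilities}\label{Sstable}

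Put $\Delta_n=p(n)-p_c$.

\begin{prop}\label{Ptwo}
There is $c_*\in(0,1/8)$ such that, for every $n$-critical measure, every edge $e$ and every power of two $t\le c_*n$,
\[
a_e(t)\asymp\pi_2(t)\qquad\text{and}\qquad\Delta_n\,t^3a_e(t)\lesssim(t/n)^\kappa.
\]
\end{prop}

\begin{proof}
Taking $c_*$ small, we may assume that $n$ is large. Say that $t$ is \emph{good} if $1/C_1\le a_e(t)/\pi_2(t)\le C_1$ for all $e$ and all $n$-critical measures. The constant $C_1$ is chosen below. Integrate Lemma~\ref{Lcount} over $q\in[p_c,p(n)]$, with $n/16<R\le n/8$. For good $t$ this gives
\begin{equation}\label{good}
\Delta_n\,t^3a_e(t)\le CC_1^2(t/n)^\kappa.
\end{equation}
It remains to prove by induction that every power of two $t\le c_*n$ is good. For $t\le R_0$ this follows from finite energy, if $C_1$ is large.

For larger $t$, now put $R=2^{12}t$, and translate so that $e=\{z,z'\}$ with $|z|=4R$. For $u\in[0,1]$, let $\P^u$ have parameter $p_c$ outside $B(z,t)$. On the edges of $B(z,t)$, let it interpolate linearly from $p_c$ to the given parameters. Put $g(u)=\P^u(e\text{ is pivotal for }E)$. By Proposition~\ref{PQM} and Lemma~\ref{Ltop},
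\begin{equation}\label{ends}
g(0)\asymp\pi_2(t),\qquad g(1)\asymp a_e(t),
\end{equation}
with constants not depending on $C_1$.

Let $e'$ be an edge of $B(z,t)$ with an endpoint $y$ at distance $\ell\ge8$ from $z$. Let $s\in(\ell/8,\ell/4]$ be a power of two. Suppose that the state of $e'$ decides whether $e$ is pivotal. Then $\cA_e(s)$ and $\cF_z(256s)$ occur. So does $\cA_{e'}(s)$, centered at $y$, since otherwise $e'$ affects no connection between vertices outside $B(y,s)$. These three events use disjoint sets of edges. By Proposition~\ref{PQM}, their intersection has probability at most $Cg(u)\P^u(\cA_{e'}(s))$. For each of the finitely many edges closer to $z$, finite energy gives the bound $Cg(u)$.

There are $O(s^3)$ edges with a given $s$. Russo's formula and \eqref{good} at the smaller scales therefore give
\[
|(\log g)'(u)|\le CC_1^2\sum_{s\le t/4}(s/n)^\kappa\le CC_1^2c_*^\kappa.
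\]
First choose $C_1$ large in terms of the constants in \eqref{ends}. Then choose $c_*$ so that the last bound is at most $1$. This makes $t$ good.
\end{proof}

\begin{prop}\label{Pone}
We have $\P_{p(n)}(0\lr\partial B(n))\lesssim\pi(n)$. Moreover, for $1\le t\le n$,
\[
\P\bigl(0\lr\partial B(n)\text{ at level }p(n),\ 0\nlr\partial B(t)\text{ at level }p_c\bigr)\lesssim(t/n)^\kappa\pi(n).
\]
\end{prop}

\begin{proof}
Bounded $n$ is trivial. Let $1\le t\le c_*n$. Let $g(q)$ be the probability of $0\lr\partial B(n)$ when the edges of $B(t)$ have parameter $q$ and all others have parameter $p(n)$. Suppose that an edge $e$ of $B(t)$, with an endpoint at distance $\ell\ge8$ from $0$, is pivotal. Put $r=\lfloor\ell/2\rfloor$, and let $s\in(\ell/8,\ell/4]$ be a power of two. Then the independent events $0\lr\partial B(r)$, $\cA_e(s)$ and $B(4r)\lr\partial B(n)$ all occur. By \eqref{QM1}, this has probability at most $Cg(q)a_e(s)$. Summing as before and using Proposition~\ref{Ptwo},
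\[
\log\frac{g(p(n))}{g(p_c)}\lesssim(t/n)^\kappa.
\]
Since $g(p_c)\le\pi(t)$, the choice $t=c_*n$ proves the first assertion. The probability in the second is at most $g(p(n))-g(p_c)\lesssim(t/n)^\kappa g(p(n))$. For $t>c_*n$, the second assertion follows from the first.
\end{proof}

The width of the window is given by the same formula as in the plane \cite{Kesten}.

\begin{corollary}\label{Cwindow}
$\Delta_n\,n^3\pi_2(n)\asymp1$.
\end{corollary}

\begin{proof}
We may assume that $n$ is large. Let $t$ be the largest power of two not exceeding $c_*n$. At $p_c$, Proposition~\ref{PQM} and Lemma~\ref{Ltop} give $\pi_2(2^{-12}R)\lesssim\pi_2(R/2)$ for all large $R$. Hence $\pi_2(t)\asymp\pi_2(n)$, and the upper bound follows from Proposition~\ref{Ptwo}.

By Proposition~\ref{Pcriterion}, there is a fixed multiple $r$ of $n$ with $\P_{p(n)}(B(r)\lr\infty)\ge1/2$. Let $G=\{B(r)\lr\partial B(2Mr)\}$. Raise the parameter from $p_c$ to $p(n)$ on the edges of $\{2r\le|y|\le Mr\}$ only. Afterwards this shell is crossed with probability at least $1/2$. Extending the crossing at both ends by Lemmas~\ref{Lfeng}(ii) and~\ref{Ljoin}, we see that $G$ then has probability at least $c$, uniformly in $M$. By \eqref{G1}, we can fix $M$ with $\P_{p_c}(G)\le c/2$. If a modified edge $e$ is pivotal for $G$, then $\cA_e(t)$ occurs. Russo's formula and Proposition~\ref{Ptwo} give $1\lesssim\Delta_n n^3\pi_2(t)$.
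\end{proof}

\section{Confining the invasion: Proof of Theorem~\ref{Tweights}}\label{Sconfine}

Let $\cC_p$ be the set of vertices in infinite $p$-open clusters. Fix $k_0$ with $2^{k_0}\ge r_0$. Put $p_k=p(2^k)$ for $k\ge k_0$, and $p_{k_0-1}=1$. For an interval $[q^-,q^+]$ of levels, a \emph{stray path} is a $q^+$-open path which avoids $\cC_{q^-}$.

\begin{lemma}\label{Lstray}
There is $J<\infty$ with the following property. For every $k\ge k_0$, the interval $[p_k,p_{k-1}]$ can be cut into $J$ intervals, for each of which
\[
\P\bigl(\text{a stray path joins }B(s)\text{ to }\partial B(2s)\bigr)\le Ce^{-c(s/2^k)^\alpha}\qquad\text{for all }s\ge1.
\]
\end{lemma}

We say that these intervals have \emph{rank} $k$.

\begin{proof}
Let $\ell=2^k$ and $[q^-,q^+]\subset[p_k,p_{k-1}]$, and call the probability $b(s)$. Put $h=\ell/2$ if $k>k_0$, and $h=0$ if $k=k_0$. For an integer $s\ge2\ell$, let $G$ be the event that a stray path joins $B(h)$ to $\partial B(s)$. We first show that
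\begin{equation}\label{harris}
\delta_1\P(G)\le\P\bigl(G,\ B(h)\cap\cC_{q^-}=\varnothing\bigr).
\end{equation}
This is trivial if $h=0$. Otherwise, replace $\cC_{q^-}$ by the set $Z$ of vertices of $B(N)$ joined to $\partial B(N)$ at level $q^-$. Given $Z$, the edges not touching $Z$ still have independent uniform weights. So the conditional probability of $G$ is a decreasing function of $Z$. So is the indicator that $Z$ misses $B(h)$, which has mean at least $\delta_1$ by \eqref{block}. Apply the Harris inequality and let $N\to\infty$ to get \eqref{harris}.

Write $F_s(q)=\P_q(B(h)\lr\partial B(s))$. The right side of \eqref{harris} is at most $F_s(q^+)-\P_{q^-}(B(h)\lr\infty)$. Cover $B(s)$ by boxes of radius $h$ and use \eqref{super}. This gives
\begin{equation}\label{first}
b(s)\lesssim(s/\ell)^3\bigl(F_s(q^+)-F_s(q^-)+e^{-c(s/\ell)^\alpha}\bigr).
\end{equation}
The case $q^+=q^-$ shows that a finite $q^-$-open cluster joins $B(s)$ to $\partial B(2s)$ with probability at most $Ce^{-c(s/\ell)^\alpha}$.

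Now we renormalize. Call $z$ \emph{bad} if there is a $q^+$-open path in $B(z,2s)$ from $B(z,s)$ to $\partial B(z,2s)$, no vertex of which is joined to $\partial B(z,4s)$ at level $q^-$. This depends only on $B(z,4s)$ and has probability at most $b(s)$. If a stray path joins $B(z,s)$ to $\partial B(z,2s)$, then either $z$ is bad or a finite $q^-$-open cluster joins $B(z,2s)$ to $\partial B(z,4s)$.

Cover $\partial B(20s)$ and $\partial B(40s)$ by boundedly many boxes of radius $s$ centered on them. A stray path between these surfaces meets a box of each cover, and the two centers are bad independently. Thus
\[
b(20s)\le C_2\,b(s)^2+C_2e^{-c(s/\ell)^\alpha}.
\]
Put $s_0=M\ell$ with $M$ a large integer constant. The function $F_{s_0}$ is continuous and increasing, so we can cut $[p_k,p_{k-1}]$ into $J$ intervals on which it increases by at most $1/J$. By \eqref{first}, $b(s_0)\le e^{-1}/(2C_2)$ once $M$ and then $J$ are large. Since $20^\alpha<2$ and $M$ is large, induction gives
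\[
b(20^js_0)\le\exp(-20^{j\alpha})/(2C_2).
\]
Other values of $s$ follow by covering with a bounded number of smaller boxes.
\end{proof}

Let $D(p,n)$ be the event that the invasion, stopped when it first reaches $\partial B(n)$, contains no vertex of $\cC_p$.

\begin{prop}\label{Pconfine}
For $k\ge k_0$ and $n\ge1$, we have $\P(D(p_k,n))\le Ce^{-c(n/2^k)^\alpha}$.
\end{prop}

\begin{proof}
We first record a deterministic fact. Let $v$ be the first invaded vertex of $\cC_q$. From then on a $q$-open edge is always available, so all later edges are $q$-open. If $v\ne0$, the edge used to reach $v$ has weight above $q$, and hence so does every other edge available at that step. It follows that
\begin{equation}\label{fact}
\text{from the time $v$ is reached, the invasion grows a connected $q$-open graph from $v$.}
\end{equation}

List the endpoints of the intervals of rank at most $k$ as $1=q_0\ge q_1\ge\dots\ge p_k$. Suppose that $D(p_k,n)$ occurs. Split the vertices of the stopped invasion into pieces. The $i$th piece runs from the first visit to $\cC_{q_i}$ up to, but not including, the first visit to $\cC_{q_{i+1}}$. By \eqref{fact}, it is connected by stray paths for $[q_{i+1},q_i]$. Each nonempty piece contains $0$ or is adjacent to an earlier piece. So the diameters of the pieces add up to at least $n-J(k+1)$.

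We may assume that $n/2^k$ is large, so that this sum exceeds $n/2$. Then some piece, of rank $j\le k$, has diameter at least $s_j=2^{-(k-j)/2}n/(10J)$. Cover $B(n)$ by boxes of radius $\lfloor s_j/4\rfloor$. Lemma~\ref{Lstray} gives
\[
\P(D(p_k,n))\lesssim\sum_{j\le k}2^{3(k-j)/2}\exp\bigl(-c(2^{(k-j)/2}n/2^k)^\alpha\bigr)\lesssim e^{-c(n/2^k)^\alpha}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tweights}]
If $W_n>p_k$, then $D(p_k,n)$ occurs. If $W_n\le p_k$, then $B(n)$ meets $\cC_{p_k}$. By Proposition~\ref{Pconfine} and \eqref{decay},
\[
\P(W_n>p_k)\lesssim e^{-c(n/2^k)^\alpha},\qquad\P(W_n\le p_k)\lesssim(n/2^k)^\kappa.
\]
Take $2^k$ close to $n/M$ in the first bound and close to $Mn$ in the second, with $M$ large. For fixed $M$, Corollary~\ref{Cwindow} and the monotonicity of $\pi_2$ bound $n^3\pi_2(n)(p_k-p_c)$ from above in the first case and from below in the second.
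\end{proof}

\section{Volumes and ponds: Proofs of Theorems~\ref{Tpoint}--\ref{Tpond}}\label{Sproofs}

Bounded distances are trivial, so we assume that $n$ is large.

\subsection{Upper bounds}

\begin{proof}[Proof of Theorem~\ref{Tlarge}]
Let $n=|x|$, $m=\lfloor n/2\rfloor$ and $n/16<2^k\le n/8$. Write $D_j=D(p_j,m)$. For $k_0\le j\le k$, let $U_j$ be the event that $x\lr\partial B(x,2^j)$ at level $p_j$ and, in case $t\le2^j$, that $x\nlr\partial B(x,t)$ at level $p_c$. By Proposition~\ref{Pone},
\[
\P(U_j)\lesssim(t/2^j)^\kappa\pi(2^j).
\]
If $x\in\IPC$ and $D_j$ fails, then $x\in\cC_{p_j}$ by \eqref{fact}. Consider the largest $j\le k$ for which $D_j$ fails. We see that the event in the theorem is contained in
\[
D_{k_0}\cup U_k\cup\bigcup_{k_0\le j<k}(U_j\cap D_{j+1}).
\]

To decouple, let $D'_{j+1}$ be the event that no $p_{j+1}$-open path joins the stopped invasion to infinity without using the edges of $B(x,2^j)$. It contains $D_{j+1}$ and is independent of $U_j$. If it occurs and $B(x,2^j)\nlr\partial B(x,2^{j+1})$ at level $p_{j+1}$, then $D_{j+1}$ occurs. The weights in $B(m)$ determine the stopped invasion, and given these weights both events are decreasing. The Harris inequality and \eqref{block} give $\delta_1\P(D'_{j+1})\le\P(D_{j+1})$.

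By Proposition~\ref{Pconfine} and \eqref{G1}, the probability in the theorem is at most a constant times
\[
e^{-cn^\alpha}+\sum_{j\le k}(t/2^j)^\kappa\pi(2^j)e^{-c(n/2^j)^\alpha}\lesssim(t/n)^\kappa\pi(n).\qedhere
\]
\end{proof}

Taking $t=|x|$ proves the upper bound in Theorem~\ref{Tpoint}.

\subsection{Lower bounds}

Fix a level $p$. The invasion fills a finite $p$-open cluster before it takes any edge of weight above $p$. We can therefore run it one cluster at a time. Put $v_1=0$ and $Z_0=\varnothing$. If the $p$-open clusters of $v_1,\dots,v_i$ are finite, let $Z_i$ be their union, and let $v_{i+1}$ be the outer endpoint of the lightest edge leaving $Z_i$. Each $Z_i$ is contained in the IPC. Given $Z_{i-1}$ and the weights of the edges touching it, all other weights are independent and uniform.

Let $G_m$ be the event that, for some $i$, we have $Z_{i-1}\subset B(m)$ and $v_i\lr\partial B(2m)$ at level $p$. There is at most one such $i$. If $D(p,m)$ fails, then $G_m$ occurs. Thus
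\begin{equation}\label{steps}
1-\P(D(p,m))\le\P(G_m)=\sum_i\E\bigl[\mathbf 1_{\{Z_{i-1}\subset B(m)\}}\,\P_p(v_i\lr\partial B(2m)\text{ off }Z_{i-1})\bigr].
\end{equation}

To make a cluster finite we use the bound
\begin{equation}\label{wall}
\P_{p_k}(B(N)\nlr\partial B(2N))\ge\exp\bigl(-C(N/2^k)^2\bigr)\qquad\text{for even }N\ge2^{k+2}.
\end{equation}
It follows from \eqref{block} and the Harris inequality, by covering $\partial B(3N/2)$ with boxes of radius $2^k$.

\begin{proof}[Proof of the lower bound in Theorem~\ref{Tpoint}]
Let $n=|x|$ and $m=\lfloor n/4\rfloor$. By Proposition~\ref{Pconfine}, we can choose $p=p_k$ with $cn\le2^k\le m$ and $\P(G_m)\ge1/2$.

Fix $Z_{i-1}\subset B(m)$ and $v_i$, and work in the graph $B(2n)\setminus Z_{i-1}$. Any path from $v_i$ to $\partial B(2m)$ is joined to any path from $x$ to $\partial B(x,m)$ with probability at least $c$. This is Lemma~\ref{Lchain}, for a chain of boxes of radius $m/(2K)$ centered in $\{2m\le|y|\le n\}$. By Lemma~\ref{Lfeng}(iii),
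\[
\P_p(v_i\lr x\text{ in }B(2n)\setminus Z_{i-1})\gtrsim\pi(m)\,\P_p(v_i\lr\partial B(2m)\text{ off }Z_{i-1}).
\]
Sum over $i$ as in \eqref{steps}. With probability at least $c\pi(n)$, there is an $i$ with $Z_{i-1}\subset B(m)$ and $v_i\lr x$ in $B(2n)$. This event depends only on the weights in $B(2n)$. Independently, $B(2n)\nlr\partial B(4n)$ at level $p$ with probability at least $c$, by \eqref{wall}. When both events occur, the cluster of $v_i$ is finite and contains $x$, so $x\in\IPC$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tvolume}]
Theorem~\ref{Tpoint} and \eqref{G1} give $\E V_n\asymp n^3\pi(n)$. Markov's inequality then controls the upper tail. For the lower tail we show that, for every large power of two $M$,
\begin{equation}\label{lowertail}
\P\bigl(V_n\le n^3\pi(n)/A\bigr)\le Ce^{-cM^\alpha},\qquad A=\exp(\exp(C_3M^2)),
\end{equation}
where $C_3$ is a large constant. We may assume that $n$ is a power of two and, since $V_n\ge1$, that $n^3\ge A$. As in \cite{GLZ}, we mark vertices independently with probability $1-e^{-h}$, here with $h=A/(n^3\pi(n))$. The left side of \eqref{lowertail} is at most $e$ times the probability that $\IPC\cap B(n)$ has no mark.

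Let $N=\lceil\exp(C_4M^2)\rceil$, where $C_4$ is large and $C_3$ is larger still. Consider the radii $m=n/4^j$ for $1\le j\le N$. At radius $m$ we use the level $p=p(m/M)$. Put $\ell=\lfloor m/(8KM)\rfloor$. The choice of $A$ ensures that $m/M\ge2^{k_0}$, $\ell\ge1$ and $h\ell^3\pi(\ell)\ge1$.

\begin{claim}
Every path $\gamma$ from $B(m+1)$ to $\partial B(2m)$ is joined to a mark in $B(2m)\setminus B(m)$, at level $p_c$, with probability at least $1-e^{-cM}$.
\end{claim}

Indeed, there are $M$ disjoint boxes $B(w,K\ell)\subset B(2m)\setminus B(m)$ with $w\in\gamma$. For one such box, let $X$ count the $y\in B(w,\ell)$ joined both to $\partial B(y,\ell)$ and to $\gamma$ inside the box. Lemmas~\ref{Lfeng}(ii) and~\ref{Ljoin} give $\E X\gtrsim\ell^3\pi(\ell)$. By \eqref{pair} and \eqref{G1}, $\E X^2\lesssim(\ell^3\pi(\ell))^2$. Hence, with probability at least $c$, we have $X\ge c\ell^3\pi(\ell)$ and one of the counted vertices is marked. The boxes are independent, and the claim follows.

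Let $G_m^*$ be the event that $G_m$ occurs and the corresponding $v_i$ is joined to a mark in $B(2m)$ at level $p$. Represent the possible mark at each vertex by a pendant edge. Apply Lemma~\ref{Lfeng}(i) to each term of \eqref{steps}, with $T$ the set of pendant vertices. With the claim and Proposition~\ref{Pconfine}, this gives $\P(G_m^*)\ge1-Ce^{-cM^\alpha}$.

Let $Q_m$ be the event that $B(2m)\nlr\partial B(4m)$ at level $p(m/M)$. On $G_m^*\cap Q_m$, the cluster of $v_i$ is finite, so $\IPC\cap B(n)$ has a mark. The $N$ events $Q_m$ are independent. By \eqref{wall}, they all fail with probability at most $e^{-M}$. The event that $m$ is the \emph{largest} radius for which $Q_m$ occurs does not depend on the edges of $B(2m)$, and so it is independent of $G_m^*$. Summing over $m$ proves \eqref{lowertail}, and tightness follows.

Finally, let $n_j=\lfloor\exp(\exp\sqrt j)\rfloor$ and take $M$ of order $j^{1/5}$. Then $A=n_j^{o(1)}$ and the bounds in \eqref{lowertail} are summable. Also $\P(V_{n_j}>j^2\E V_{n_j})\le j^{-2}$. By the Borel--Cantelli lemma, $V_{n_j}=n_j^{3+o(1)}\pi(n_j)$ almost surely. Since $\log n_{j+1}/\log n_j\to1$, monotonicity of $V_n$ and \eqref{G1} extend this to all $n$.
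\end{proof}

\subsection{The first pond}

\begin{proof}[Proof of Theorem~\ref{Tpond}]
The lower bounds hold because $C_0\subset\cP$. Let $|x|=n$ and $n/16<2^k\le n/8$. If $x\in\cP$, then $0$ and $x$ lie in the same finite $q$-open cluster for some $q$. If $q\le p_k$, both have $p_k$-open arms of length $2^k$. This has probability at most $C\pi(n)^2$, by Proposition~\ref{Pone}.

Otherwise $q$ lies in an interval $[q^-,q^+]$ of some rank $j\le k$. The cluster avoids $\cC_{q^-}$, so a stray path crosses from $B(s)$ to $\partial B(2s)$, where $s=\lfloor n/4\rfloor$. In addition, $0$ and $x$ have $p_{j-1}$-open arms of length $2^{j-1}$. Condition on all weights outside the two boxes of radius $2^{j-1}$ around $0$ and $x$. Lowering the remaining weights can only help the arms. It can only hinder the stray crossing, since it enlarges $\cC_{q^-}$. The Harris inequality, Lemma~\ref{Lstray} and Proposition~\ref{Pone} give
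\[
\P(x\in\cP)\lesssim\pi(n)^2+\sum_{k_0\le j\le k}\pi(2^j)^2e^{-c(n/2^j)^\alpha}\lesssim\pi(n)^2.
\]
By \eqref{G2}, this is the second assertion. The same argument with only the arm at $0$ proves the first. Combining the two with Markov's inequality and \eqref{G1},
\[
\P\bigl(|\cP|\ge n^3\pi(n)\bigr)\lesssim\pi(n)+\frac1{n^3\pi(n)}\sum_{x\in B(n)}\pi(|x|)^2\lesssim\pi(n).
\]
Given $v$, let $n$ be the largest power of two with $n^3\pi(n)\le v$. Then $\P(|\cP|\ge v)\lesssim\pi(n)\lesssim\pi(2n)$, and $\pi(2n)\lesssim\P(|C_0|\ge v)$ by \eqref{G3}.
\end{proof}

\end{document}
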